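\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Spherically averaged Carleson estimates]{Spherically averaged Carleson estimates for the Laplacian, and the failure of Carleson's theorem on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Carleson's theorem extends to spherical partial sums in every dimension once they are averaged in $L^2$ over the angular variable. This holds for Fourier integrals in the sharp range of mixed norm spaces, and for eigenfunction expansions on any flat ball of any Riemannian manifold. Without the average the second statement is false. Every closed manifold of dimension at least two carries a smooth metric and a continuous function whose expansion diverges almost everywhere on a flat ball, and the Rademacher--Menshov logarithm cannot be improved.
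\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Riemannian manifold of dimension $n\ge2$, and let $H$ be a non-negative self-adjoint extension of $-\Delta$ from $C_c^\infty(X)$. The projections
$$E_R=1_{[0,R]}(\sqrt H)$$
are the partial sums of the eigenfunction expansion. On $\R^n$ they are the spherical partial Fourier integrals, which we denote by $S_R$.

We consider Lusin's problem for these operators: does $E_Rf\to f$ almost everywhere for all $f\in L^2$? On the line and the circle this is Carleson's theorem \cite{carleson}. The general result available in higher dimensions comes from the Rademacher--Menshov theorem.

\begin{theorem}\label{known-log}\cite{meaney,cs,cdy}
Let $X$ be $\R^n$ or a closed manifold. If $\log(2+H)f\in L^2$, then $E_Rf\to f$ almost everywhere.
\end{theorem}

On a closed manifold this implies that $E_Rf=o(\log R)$ almost everywhere for every $f\in L^2$. To our knowledge it has remained open whether the logarithm is needed. On $\R^n$ there are further results in polar co-ordinates.

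\begin{definition}
We call $p$ \emph{admissible} if $\frac{2n}{n+1}<p<\frac{2n}{n-1}$, and we write
$$\|f\|_{L^p_rL^2_\omega}=\Big(\int_0^\infty\|f(r\,\cdot)\|_{L^2(S^{n-1})}^p\,r^{n-1}dr\Big)^{1/p}.$$
\end{definition}

C\'ordoba \cite{cordoba} and Mockenhaupt \cite{mock} proved that a single $S_R$ is bounded on $L^p_rL^2_\omega$ exactly when $p$ is admissible; see \cite{crs,dmos} for weighted versions. Kanjin \cite{kanjin} and Prestini \cite{prestini} proved that $\sup_R|S_Rf|$ is bounded on radial $L^p$ functions in the same range; see \cite{rs} for the endpoints. The radial theorem involves a Bessel function of one fixed order, and its proof is not uniform in that order.

Tao \cite{tao} recovered a false endpoint Strichartz estimate by averaging in $L^2$ over angles, which reduced it to a maximal estimate for Bessel functions, uniform in the order. Applying this idea to Lusin's problem gives the following theorem, which contains the mixed norm theorem and the radial theorem.

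\begin{theorem}\label{euclid}
If $p$ is admissible, then
\begin{equation}\label{main}
\Big(\int_0^\infty\sup_{R>0}\|S_Rf(r\,\cdot)\|_{L^2(S^{n-1})}^p\,r^{n-1}dr\Big)^{1/p}\lesssim\|f\|_{L^p_rL^2_\omega}.
\end{equation}
For every $f\in L^p_rL^2_\omega$ we have $S_Rf(r\,\cdot)\to f(r\,\cdot)$ in $L^2(S^{n-1})$ for almost every $r$.
\end{theorem}

The range of $p$ is sharp, since it is already sharp for one $S_R$. When $p=2$ the estimate depends only on the local geometry.

\begin{theorem}\label{local}
Suppose that an open subset of $X$ is isometric to the Euclidean ball $\{|x|<r_1\}$, and let $r_0<r_1$. Then
\begin{equation}\label{main-local}
\int_0^{r_0}\sup_{R>0}\|E_Rf(r\,\cdot)\|_{L^2(S^{n-1})}^2\,r^{n-1}dr\lesssim\|f\|_{L^2(X)}^2,
\end{equation}
with a constant depending only on $n,r_0,r_1$. For every $f\in L^2(X)$ we have $E_Rf(r\,\cdot)\to f(r\,\cdot)$ in $L^2(S^{n-1})$ for almost every $r<r_1$.
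\end{theorem}

\begin{corollary}
The spherical partial sums of the Fourier series of $f\in L^2(\T^n)$ converge in $L^2$ on almost every small sphere about any given point. So do the Dirichlet and Neumann expansions of an $L^2$ function on any open subset of $\R^n$.
\end{corollary}

Our last result shows that the average in Theorem \ref{local} cannot be removed. It answers Lusin's problem for general closed manifolds in the negative.

\begin{theorem}\label{neg}
Let $X$ be a closed manifold of dimension $n\ge2$, and let $\beta$ be a positive non-decreasing function with $\beta(R)=o(\log R)$. Then there are a $C^\infty$ metric on $X$, a ball $B\subset X$ on which this metric is flat, and a continuous function $f$ vanishing on $B$, such that
$$\limsup_{R\to\infty}\frac{|E_Rf(x)|}{\beta(R)}=\infty\qquad\text{for almost every }x\in B.$$
\end{theorem}

By partial summation, the logarithm in Theorem \ref{known-log} is therefore optimal in the class of closed manifolds. The almost everywhere localization principle, which holds on $\R^n$ \cite{cs}, also fails in this class; see \cite{ashurov} for its history. We do not settle the pointwise problem for $\R^n$, the flat torus or the round sphere.

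We prove Theorem \ref{euclid} in Section \ref{s-euclid}, apart from one singular integral which is treated in Section \ref{s-sing}. As in \cite{tao}, we pass to a single spherical harmonic, decompose the Bessel function about its turning point, and gain a power by the linearized $TT^*$ argument of Stein \cite{stein}. Section \ref{s-local} deduces Theorem \ref{local} from the lemma of Christ and Kiselev \cite{ck}. Theorem \ref{neg} is proved in Section \ref{s-neg}, which can be read independently.

\section{The Euclidean estimate}\label{s-euclid}

We write $A\lesssim B$ if $A\le CB$, where $C$ never depends on the order $\nu$ of the Bessel function. Let $M$ be the Hardy--Littlewood maximal operator on $\R$, and let $M_qF=(M|F|^q)^{1/q}$. Functions on $(0,\infty)$ are extended by zero. We use the standard theory of $A_p$ weights \cite{grafakos}; constants depend on a weight only through its characteristic.

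For $\nu\ge0$ put $U(t)=J_\nu(\sqrt t)$ and $V(t)=\sqrt t\,J_\nu'(\sqrt t)$. Bessel's equation becomes
\begin{equation}\label{ode}
2tU'=V,\qquad 2tV'=(\nu^2-t)U.
\end{equation}
Let $T_\lambda$ be the operator on $(0,\infty)$ with kernel
\begin{equation}\label{kernel}
K_\lambda(x,y)=\frac14\int_0^\lambda U(tx)U(ty)\,dt=\frac{U(\lambda x)V(\lambda y)-V(\lambda x)U(\lambda y)}{2(x-y)}.
\end{equation}
The second equality follows from \eqref{ode} on differentiating in $\lambda$. If $Y$ is a spherical harmonic of degree $k$ and $\nu=k+\frac{n-2}2$, then by the Hecke--Bochner formula $S_R$ maps
$$r^{1-n/2}F(r^2)Y(\omega)\quad\text{to}\quad r^{1-n/2}(T_{R^2}F)(r^2)Y(\omega).$$

\begin{proposition}\label{hankel}
If $w^2\in A_2(\R)$, then for all $\nu\ge0$ and $F\in C_c^\infty(0,\infty)$,
$$\big\|\sup_{\lambda>0}|T_\lambda F|\big\|_{L^2(w)}\lesssim\|F\|_{L^2(w)}.$$
\end{proposition}

We first deduce Theorem \ref{euclid}, by an extrapolation argument like that used for a single $S_R$ in \cite{dmos}. The kernel of $S_R$ is $O_R((1+|x|)^{-(n+1)/2})$, so $f\mapsto S_Rf(x)$ is continuous on $L^p_rL^2_\omega$. By Fatou's lemma it suffices to prove \eqref{main} for finite sums of functions of the above form with $F\in C_c^\infty(0,\infty)$. For this dense class $S_Rf\to f$ uniformly, so the convergence statement will also follow.

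Put $\mathcal A(x)=\sup_R\|S_Rf(\sqrt x\,\cdot)\|_2$, $\mathcal B(x)=\|f(\sqrt x\,\cdot)\|_2$ and $d\mu=x^{n/2-1}dx$. By orthogonality of the spherical harmonics, the proposition gives
\begin{equation}\label{weighted}
\int\mathcal A^2w\,d\mu\lesssim\int\mathcal B^2w\,d\mu\qquad\text{whenever }w^2\in A_2.
\end{equation}
We need $\|\mathcal A\|_p\lesssim\|\mathcal B\|_p$, where norms are taken with respect to $\mu$. We may assume $p\ne2$. Define $s$ by $1/s=|1-2/p|$. Admissibility means that $s>n$, so we can pick $2<t<2s/n$.

Given $0\le g\in L^s(\mu)$, let $w=M_tg\ge g$. Then $w^2\in A_1$ by the Coifman--Rochberg theorem, and $\|w\|_s\lesssim\|g\|_s$ because $|x|^{n/2-1}\in A_{s/t}$. For $p>2$ the claim now follows from \eqref{weighted} by duality. For $p<2$ take $g=\mathcal B^{2-p}$ and apply \eqref{weighted} to $w^{-1}$:
$$\|\mathcal A\|_p^2\le\|w\|_s\int\mathcal A^2w^{-1}d\mu\lesssim\|\mathcal B\|_p^{2-p}\int\mathcal B^2w^{-1}d\mu\le\|\mathcal B\|_p^2.$$

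To prove the proposition we need a form of the classical uniform asymptotics for $J_\nu$. Put
$$\kappa=(1+\nu)^{4/3},\qquad D(t)=|t-\nu^2|+\kappa,$$
and for $t\ge\nu^2+\kappa$ put
$$\Phi(t)=\sqrt{t-\nu^2}-\nu\arccos\frac\nu{\sqrt t}-\frac\pi4,\qquad\eta(t)=\frac t{(t-\nu^2)^{3/2}}.$$
Then $\Phi'(t)=\sqrt{t-\nu^2}/(2t)$. The function $\eta$ is decreasing, and $\eta(t)\le2(\kappa/(t-\nu^2))^{1/2}$.

\begin{lemma}\label{bessel}
For $t\ge\nu^2+\kappa$ we have
\begin{equation}\label{osc}
(t-\nu^2)^{1/4}U(t)-i(t-\nu^2)^{-1/4}V(t)=\sqrt{2/\pi}\,e^{i\Phi(t)}+O(\eta(t))
\end{equation}
and $K_1(t,t)\lesssim1/(\eta(t)D(t))$. For $0<t\le\nu^2+\kappa$ we have
\begin{equation}\label{decay}
\kappa^{1/4}|U(t)|+\kappa^{-1/4}|V(t)|\lesssim e^{-D(t)/2\kappa}
\end{equation}
and $K_1(t,t)\lesssim1/D(t)$. In particular $|U|\lesssim D^{-1/4}$ and $|V|\lesssim D^{1/4}$ everywhere.
\end{lemma}

\begin{proof}
Let $Z$ be the left-hand side of \eqref{osc}. By \eqref{ode},
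$$Z'=i\Phi'Z+\frac{\overline Z}{4(t-\nu^2)}.$$
The function $W=Z-\frac{i\eta}4\overline Z$ satisfies $|W|\sim|Z|$ and
$$W'-i\Phi'W=-\frac{i\eta'}4\overline Z-\frac{i\eta}{16(t-\nu^2)}Z=O(|\eta'||W|).$$
By the asymptotics for fixed $\nu$, $e^{-i\Phi}W\to\sqrt{2/\pi}$ at infinity. Gronwall's inequality now gives \eqref{osc}.

The bound \eqref{decay} is trivial for $\nu\le10$, so let $\nu>10$. The functions $u=\kappa^{1/4}U$ and $v=\kappa^{-1/4}V$ satisfy
$$u'=\frac{\kappa^{1/2}}{2t}v,\qquad v'=\frac{\nu^2-t}{2t\kappa^{1/2}}u.$$
When $|t-\nu^2|\le\kappa$ the coefficients are $O(1/\kappa)$, so $u,v=O(1)$ there by \eqref{osc} and Gronwall's inequality. Both functions are positive near $0$, hence on all of $(0,\nu^2]$. Thus $(u+v)'\ge(u+v)/2\kappa$ for $t\le\nu^2-\kappa$, which proves \eqref{decay}.

Finally, $K_1(t,t)=\frac1{4t}\int_0^tU^2$. For $t\ge\nu^2+\kappa$ this is $O(D^{1/2}/t)$, as claimed. For smaller $t$ it is $O(\kappa^{-1/2}\min(1,\kappa/t)e^{-D/\kappa})$. Since $t+D(t)\gtrsim\kappa^{3/2}$, this is $O(\kappa^{-1}e^{-D/2\kappa})=O(1/D)$.
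\end{proof}

We may take $F$ real. Given $x$ and $\lambda$, define the turning point $b$ and the regularized distance $d$ to it by
$$b=\nu^2/\lambda,\qquad d=|x-b|+\kappa/\lambda.$$
We split the integral defining $T_\lambda F(x)$ at $|x-y|=d/100$. When bounding a piece pointwise by a maximal function we may rescale to $\lambda=1$, so that $d=D(x)$.

Consider first the region $|x-y|\ge d/100$. By H\"older's inequality, the part of the term $V(x)U(y)$ in \eqref{kernel} with $|x-y|\sim2^md$ contributes at most a constant times
$$\frac{d^{1/4}}{2^md}\int_{|x-y|\lesssim2^md}|y-b|^{-1/4}|F(y)|\,dy\lesssim2^{-m/4}M_qF(x)$$
for any $q>4/3$. The hypothesis $w^2\in A_2$ implies $w\in A_{3/2}$, and hence $w\in A_{2/q}$ for some $q>4/3$. For this $q$ the operator $M_q$ is bounded on $L^2(w)$, which disposes of this term.

Next take the term $U(x)V(y)$. If $y\le b+4d$, Lemma \ref{bessel} gives $|U(x)V(y)|\lesssim e^{-|x-y|/2d}$, and the contribution is $O(MF(x))$. On the remaining intervals
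$$L<y-b\le2L,\qquad L=2^md,\quad m\ge2,$$
we apply \eqref{osc} to $V(y)$. Since $\eta(y)\lesssim2^{-m/2}$, the error contributes $O(2^{-m/4}MF(x))$. Returning to general $\lambda$, the main term contributes $O(2^{m/4}T^mF(x))$, where
$$T^mF(x)=\sup_\lambda\Big|\int_{L<y-b\le2L}e^{i\Phi(\lambda y)}\Big(\frac{y-b}L\Big)^{1/4}\frac{F(y)}{y-x}\,dy\Big|.$$
The factor $2^{m/4}$ has to be recovered from the oscillation.

\begin{lemma}\label{ttstar}
We have $\|T^mF\|_2\lesssim2^{-m/2}\|F\|_2$.
\end{lemma}

This is enough. Indeed $T^mF\lesssim MF$, and $w^s\in A_2$ for some $s>2$, so the $T^m$ are uniformly bounded on $L^2(w^s)$. Linearizing and interpolating with change of measure gives the bound $2^{-\frac m2(1-1/s)}$ on $L^2(w)$, and $\frac12(1-\frac1s)>\frac14$.

\begin{proof}
Linearize the supremum by a measurable function $\lambda(x)$ with finitely many values. Primes on $\lambda,b,d,L$ will refer to a second point $x'$. The $TT^*$ kernel has the form
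$$\mathcal K(x,x')=\int e^{i(\Phi(\lambda y)-\Phi(\lambda'y))}a(y)\,dy,$$
where $a$ is supported in the intersection of the two intervals of integration and has supremum and total variation $O(1/LL')$. By symmetry assume $L\ge L'$. Then $|\mathcal K|\lesssim1/L$, and $\mathcal K=0$ unless $|x-x'|\le5L$.

Suppose $|x-x'|>4d$. Then $|b-b'|\ge|x-x'|/2$, and in particular $\nu>0$. The derivative of the phase is
$$\frac{\lambda-\lambda'}{2\big(\sqrt{\lambda y-\nu^2}+\sqrt{\lambda'y-\nu^2}\big)},$$
which is monotone in $y$. Also $|\lambda-\lambda'|=\lambda\lambda'|b-b'|/\nu^2$. Van der Corput's lemma gives
$$|\mathcal K(x,x')|\lesssim\frac{\nu^2\big(\sqrt{\lambda L}+\sqrt{\lambda'L'}\big)}{\lambda L\,\lambda'L'\,|x-x'|}\lesssim\frac{2^{-3m/2}}{|x-x'|},$$
because $\lambda L,\lambda'L'\ge2^m\kappa$ and $\nu^2\le\kappa^{3/2}$.

Thus, when $L\ge L'$, the kernel is majorized by a decreasing function of $|x-x'|$ which depends only on $L$ and $m$ and has integral $O(2^{-m}+m2^{-3m/2})$. Consequently
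$$\iint|\mathcal K(x,x')G(x)G(x')|\,dx\,dx'\lesssim2^{-m}\int|G|\,MG\lesssim2^{-m}\|G\|_2^2.\qedhere$$
\end{proof}

It remains to consider $|x-y|<d/100$. Again take $\lambda=1$; then $D(y)\sim d$. By Cauchy--Schwarz, $|K_1(x,y)|^2\le K_1(x,x)K_1(y,y)$. Let $C_0$ be a large absolute constant. If $x-\nu^2\le C_0\kappa$, Lemma \ref{bessel} gives $|K_1(x,y)|\lesssim1/d$, and the contribution is $O(MF(x))$.

If $x-\nu^2>C_0\kappa$, write $\eta=\eta(x)\sim\eta(y)$. We claim that
$$\Big|K_1(x,y)-\frac{\sin(\Phi(x)-\Phi(y))}{\pi(x-y)}\Big|\lesssim\frac1d+\min\Big(\frac\eta{|x-y|},\frac1{\eta d}\Big).$$
The first bound in the minimum comes from inserting \eqref{osc} in \eqref{kernel}. The second holds for each of the two kernels separately. The right-hand side decreases in $|x-y|$ and has integral $O(1)$ over $|x-y|<d$, so it too contributes $O(MF(x))$. We are left with
$$T^0F(x)=\sup_{\lambda:\ \lambda x-\nu^2>C_0\kappa}\Big|\,\mathrm{p.v.}\!\int_{|x-y|<d/100}e^{i\Phi(\lambda y)}\frac{F(y)}{x-y}\,dy\Big|.$$

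\section{The singular integral}\label{s-sing}

The following lemma completes the proof of Proposition \ref{hankel}.

\begin{lemma}
If $C_0$ is large enough, then $\|T^0F\|_{L^2(w)}\lesssim\|F\|_{L^2(w)}$ for all $w\in A_2$.
\end{lemma}

There is a general theory of Carleson operators with non-linear phases \cite{bdjst}, but we need only the classical operator
$$\mathcal CF(x)=\sup_{\xi\in\R}\ \sup_{0<\alpha<\alpha'}\Big|\int_{\alpha<|x-y|<\alpha'}e^{i\xi y}\frac{F(y)}{x-y}\,dy\Big|.$$
By the weighted Carleson--Hunt theorem \cite{hy,grafakos} and Cotlar's inequality, $\mathcal C$ is bounded on $L^p(v)$ for $1<p<\infty$ and $v\in A_p$. We use it twice, linearizing the phase in $y$ at short distances and in $\lambda$ at long distances.

\begin{proof}
The operator $T^0$ commutes with dilations and involves only $|y-x|<x/50$. It therefore suffices to estimate it for $x\in[1,2]$, with $F$ supported in $[1/2,3]$. Write $\phi_\lambda(y)=\Phi(\lambda y)$, so that
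$$\phi_\lambda'(y)=\frac{\sqrt{\lambda y-\nu^2}}{2y}.$$
Given $x$ and $\lambda$, let $N$ be the power of two with $N^2\le\lambda x-\nu^2<4N^2$. Put
$$\Lambda=\nu^2+N^2,\qquad L=\frac{N^2}{100\Lambda},\qquad h=c\Big(\frac N\Lambda\Big)^{1/2},\qquad\delta=(N\Lambda)^{1/2},$$
where $c$ is a small absolute constant. Then $\Lambda/2\le\lambda\le4\Lambda$ and $L\sim d$. Since $N^3/\Lambda\gtrsim C_0^{1/2}$, the ratios $Nh$, $L/h$ and $N^2/\delta$ are as large as we please if $C_0$ is chosen after $c$.

For $|t-\lambda|\le\delta$ and $|y-x|\le2L$ we have $N^2/2\le ty-\nu^2\le5N^2$, and hence
\begin{equation}\label{symbol}
|\partial_t^i\partial_y^j\phi_t'(y)|\lesssim N^{1-2i}L^{-j}\qquad(i+j\le2).
\end{equation}
At a cost of $O(MF(x))$ we replace the truncation $d/100$ by $L$. For $|x-y|\le h$ the phase differs from its tangent line at $x$ by $O(|x-y|^2/h^2)$, so this region contributes $O(\mathcal CF(x)+MF(x))$. What remains is
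$$I=\int a(x-y)e^{i\phi_\lambda(y)}F(y)\,dy,\qquad a(t)=t^{-1}1_{h<|t|<L}.$$

We first localize $F$ in frequency. Fix a Schwartz function $\psi$ with $\int\psi=1$ and $\hat\psi$ supported in $[-1,1]$. For $\mu\in\delta\Z$ put
\begin{gather*}
I_\mu=\{y\in[1/2,3]:N^2/2\le\mu y-\nu^2\le5N^2\},\\
G_\mu(y)=1_{I_\mu}(y)\int\psi(s)e^{ihs\phi_\mu'(y)}F(y+hs)\,ds.
\end{gather*}
These depend on $N$ and $\mu$, but not otherwise on $x$ or $\lambda$. Choose $\mu$ with $|\mu-\lambda|\le\delta$. We claim that
\begin{equation}\label{replace}
|I|\lesssim\Big|\int a(x-y)e^{i\phi_\lambda(y)}G_\mu(y)\,dy\Big|+MF(x).
\end{equation}
The integral on the right equals $\int\psi(s)I(s)\,ds$, where
$$I(s)=\int a(x-y)e^{i\phi_\lambda(y)+ihs\phi_\mu'(y)}F(y+hs)\,dy.$$
If $h|s|>L$, then $|I(s)|\lesssim|s|MF(x)$ because $|a|\le1/h$. If $h|s|\le L$, put
$$e_s(y)=\phi_\lambda(y)+hs\phi_\mu'(y)-\phi_\lambda(y+hs).$$
By \eqref{symbol}, $|e_s|+L|e_s'|\le Cc(1+s^2)$ for $|y-x|\le L$, with $C$ independent of $c$. Replacing $e_s(y)$ by $e_s(x)$ thus changes $I(s)$ by $O((1+s^2)MF(x))$. Moreover
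$$\int|a(x-y+hs)-a(x-y)||F(y)|\,dy\lesssim(1+|s|)MF(x),$$
since the difference is $O(1/h)$ for $|x-y|\le2h(1+|s|)$ and is $O(h|s||x-y|^{-2}+L^{-1}1_{|x-y|\le2L})$ elsewhere. Hence
$$\int\psi(s)I(s)\,ds=I\int_{|s|\le L/h}\psi(s)e^{ie_s(x)}ds+O(MF(x)).$$
The coefficient of $I$ is $1+O(c+h/L)$, and \eqref{replace} follows.

We now linearize in $\lambda$. On $I_\mu$ let $z(y)=N\partial_t\phi_t(y)|_{t=\mu}$. Then $z'=N/(4\sqrt{\mu y-\nu^2})\sim1$, and we extend $z$ affinely to a bi-Lipschitz map of $\R$. For $|y-x|\le L$, \eqref{symbol} shows that $\phi_\lambda-\phi_\mu-\frac{\lambda-\mu}Nz$ has derivative $O(\delta^2N^{-3})=O(1/L)$, and that
$$\frac1{x-y}=\frac{z'(y)}{z(x)-z(y)}+O(1/L).$$
Change variables from $y$ to $z(y)$. The truncations are affected only where $|x-y|\sim h$ or $|x-y|\sim L$. So the integral in \eqref{replace} is $O(\mathcal C_\mu G_\mu(x))$, where
$$\mathcal C_\mu G=\big[\mathcal C\big((1_{I_\mu}e^{i\phi_\mu}G)\circ z^{-1}\big)\big]\circ z+MG.$$

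The classes $A_p$ are preserved by bi-Lipschitz maps, so the $\mathcal C_\mu$ are uniformly bounded on $L^p(v)$ for $v\in A_p$. Choose $1<q<2$ with $w\in A_{2/q}$. Summing the bounds with $p=q'$ and applying Rubio de Francia's extrapolation theorem, we obtain
\begin{equation}\label{vector}
\big\|\sup_\mu\mathcal C_\mu G_\mu\big\|_{L^2(w)}\lesssim\Big\|\Big(\sum_\mu|G_\mu|^{q'}\Big)^{1/q'}\Big\|_{L^2(w)}.
\end{equation}

On $I_\mu$ we have $\phi_\mu'\sim N\gg1/h$. Thus $G_\mu$ is unchanged if $F$ is replaced by $P_NF$, for a suitable smooth Littlewood--Paley projection $P_N$ to frequencies of size $\sim N$. For fixed $y$, the numbers $\xi_\mu=h\phi_\mu'(y)$ with $y\in I_\mu$ are separated by $\gtrsim h\delta/N=c$. For any unit interval $J$, the map $g\mapsto(\int_Jg(s)e^{is\xi_\mu}ds)_\mu$ is therefore bounded from $L^2(J)$ to $\ell^2$. It is also bounded from $L^1(J)$ to $\ell^\infty$, hence from $L^q(J)$ to $\ell^{q'}$. Summing over $J$ and using the decay of $\psi$ gives
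$$\Big(\sum_\mu|G_\mu(y)|^{q'}\Big)^{1/q'}\lesssim M_q(P_NF)(y).$$
So \eqref{vector} is $O(\|P_NF\|_{L^2(w)})$. We finish by bounding the supremum in $N$ by a square sum and applying the weighted Littlewood--Paley inequality $\sum_N\|P_NF\|_{L^2(w)}^2\lesssim\|F\|_{L^2(w)}^2$ of \cite{kurtz}.
\end{proof}

\section{The local estimate}\label{s-local}

We now prove Theorem \ref{local}. Functions of bounded spectrum are dense, so it suffices to prove \eqref{main-local}. By elliptic regularity $E_Rf$ is smooth and is right continuous in $R$, locally uniformly on $X$. Suprema may therefore be taken over rational $R$.

Let $B$ be the flat ball, and let $0<\eps<r_1-r_0$. If $m$ is an even Schwartz function with $\hat m$ supported in $[-\eps,\eps]$, then
\begin{equation}\label{speed}
m(\sqrt H)f=m(\sqrt{-\Delta_{\R^n}})(1_Bf)\qquad\text{on }\{|x|<r_0\}.
\end{equation}
Indeed, for $\varphi\in C_c^\infty(\{|x|<r_0\})$ and $|t|\le\eps$, the Euclidean wave $\cos(t\sqrt{-\Delta})\varphi$ stays in $C_c^\infty(B)$. It solves $u_{tt}+Hu=0$, so it equals $\cos(t\sqrt H)\varphi$. Integrating against $\hat m$ and taking adjoints gives \eqref{speed}.

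Fix an even Schwartz function $\chi\ge0$ with $\int\chi=1$, positive on $[0,1]$, with $\hat\chi$ supported in $[-\eps,\eps]$. Let $m_R=1_{[-R,R]}*\chi$. By \eqref{speed},
$$m_R(\sqrt H)f=-\int_0^\infty m_R'(t)\,S_t(1_Bf)\,dt\qquad\text{on }\{|x|<r_0\}.$$
Since $\|m_R'\|_1\le2$, Theorem \ref{euclid} gives \eqref{main-local} with $m_R(\sqrt H)$ in place of $E_R$.

For the difference, let $\Pi_k=1_{[k,k+1)}(\sqrt H)$ for $k\ge0$. On $[k,k+1)$ the function $1_{[0,R]}-m_R$ is a superposition of the functions $1_{[0,t]}$, with total mass $O((1+|k-R|)^{-2})$. Hence
$$\sup_R\|(E_R-m_R(\sqrt H))f(r\,\cdot)\|_2^2\lesssim\sum_k\sup_t\|E_t\Pi_kf(r\,\cdot)\|_2^2.$$
It thus suffices to prove \eqref{main-local} when $f=\Pi_kf$, uniformly in $k$.

\begin{lemma}\cite{ck}
Let $T:L^2(X)\to L^p$ be bounded and linear, with $p>2$. Then $\|\sup_t|TE_tf|\|_p\le C_p\|T\|\|f\|_2$.
\end{lemma}

In \cite{ck} the $E_t$ are multiplications by the indicators of increasing sets, and the spectral theorem puts ours in that form. The proof is unchanged when the functions in $L^p$ take values in a Hilbert space. By this lemma and H\"older's inequality, it remains to show that
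\begin{equation}\label{cluster}
\big\|r^{(n-1)/2}\|\Pi_kf(r\,\cdot)\|_2\big\|_{L^3(0,r_0)}\lesssim\|f\|_2.
\end{equation}

We use a standard device for spectral clusters \cite{sogge}. Let $\chi_k(\rho)=\chi(\rho-k)+\chi(\rho+k)$. Then $\Pi_kf=\chi_k(\sqrt H)g$ with $\|g\|_2\lesssim\|f\|_2$. By \eqref{speed}, the spherical harmonic coefficients of $r^{(n-1)/2}\Pi_kf(r\,\cdot)$ for $r<r_0$ have the form
$$\int_0^\infty\chi_k(\rho)\sqrt{r\rho}\,J_\nu(r\rho)\,g_Y(\rho)\,d\rho,\qquad\sum_Y\|g_Y\|_2^2\le\|g\|_2^2.$$
Lemma \ref{bessel} gives $|\sqrt{r\rho}\,J_\nu(r\rho)|\lesssim r^{1/4}|r-\nu/\rho|^{-1/4}$, which is bounded in $L^3(0,r_0)$ uniformly in $\nu$ and $\rho$. So each coefficient has $L^3$ norm $O(\|g_Y\|_2)$. Since $3\ge2$, Minkowski's inequality gives \eqref{cluster}. This proves Theorem \ref{local}.

\section{Negative results}\label{s-neg}

We now prove Theorem \ref{neg}. Letters from the previous proofs are reused with new meanings.

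A very small change of metric can split an eigenspace of the round sphere in a prescribed way; this idea goes back to Colin de Verdi\`ere \cite{cdv}. We choose the splitting to imitate Menshov's divergent orthogonal system, which is built from the Hilbert matrix. Spherical harmonics are negligible beyond their turning points, so the splitting can be repeated infinitely often on nested bands. The flat ball comes from a deformation of Zoll type \cite{besse}.

Let $\T=\R/2\pi\Z$ and $Z_a=(-a,a)\times\T$. A positive function $\rho(t,\theta)$ defines the metric $\rho(dt^2+d\theta^2)$, whose Laplacian is $\Delta_\rho=\rho^{-1}(\partial_t^2+\partial_\theta^2)$. The round sphere corresponds to $\rho_0=\sech^2t$; we write $\Delta_0$ for its Laplacian.

Fix a smooth positive function $\rho_*(t)$, equimeasurable with $\rho_0$, such that $\rho_*-\rho_0\in C_c^\infty(-1,1)$ and $\log\rho_*$ is affine on a subinterval of $(0,1)$. Its metric is flat over that subinterval. To construct $\rho_*$, let $\pm t(z)$ be the solutions of $\log\rho_0=z$, and fix $z_0$ with $0<t(z_0)<1$. Choose $\gamma$, supported near $z_0$ and small in $C^1$, so that $t+\gamma$ agrees near $z_0$ with the tangent line of $t$. Then set $\log\rho_*(\pm t(z)+\gamma(z))=z$.

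We regard functions on $Z_a$ as functions on the Riemannian product $Z_a\times\T^{n-2}$.

\begin{lemma}\label{block}
Let $1<b<a\le2$, $\delta>0$ and $r\in\mathbf N$. There is $c>0$ such that for every sufficiently large integer $N$ one can find
\begin{itemize}
\item a real $v\in C_c^\infty(\{b<t<a\})$ with $\|v\|_{C^r}\le1/N$,
\item a function $f\in C_c^\infty(\{b<|t|<a\})$ with $|f|\le1$,
\item numbers $N^{17}\le R_0<\dots<R_N\le2N^{17}$ and $\eps_0>0$,
\end{itemize}
with the following property. Suppose that a closed manifold $X$ contains $(Z_a,\rho)\times\T^{n-2}$ as an open subset, where $|\rho-\rho_*-v|\le\eps_0$ on $Z_a$. Then
$$\max_{p\le N}|(E_{R_p}-E_{R_0})f|\ge c\log N$$
on $Z_1\times\T^{n-2}$, outside a set of measure at most $\delta$.
\end{lemma}

We first deduce the theorem. The manifold $Z_3\times\T^{n-2}$ embeds in $\R^n$, hence in $X$. Give $X$ a metric which is the product metric determined by $\rho_*$ on $Z_2\times\T^{n-2}$. Let $2=a_1>a_2>\cdots$ decrease to $1$. For $i\ge1$ apply the lemma with $(b,a,\delta,r)=(a_{i+1},a_i,2^{-i},i)$ and $N=N_i$, obtaining $c_i,v_i,f_i$ and $R_{i,p}$. With $N_0=1$, put
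$$\rho=\rho_*+\sum_iv_i,\qquad f=\sum_i\alpha_if_i,\qquad\alpha_i=2^{-i}/N_{i-1}.$$
We choose the $N_i$ inductively, increasing rapidly. Then $\rho$ is smooth and comparable to $\rho_*$, and we use it in place of $\rho_*$ in the metric. The function $f$ is continuous and vanishes on $Z_1\times\T^{n-2}$.

On $Z_{a_i}$ the $v_j$ with $j<i$ vanish, and the sum of those with $j>i$ is as small as we wish. So the conclusion of the lemma holds for every $i$ in the final metric. Write $f-\alpha_if_i=f_<+f_>$, according as $j<i$ or $j>i$. Bounding the maximum by a square sum, we have
$$\big\|\max_p|(E_{R_{i,p}}-E_{R_{i,0}})(f_<+f_>)|\big\|_2\le N_i^{1/2}\big(N_i^{-34}\|\Delta f_<\|_2+\|f_>\|_2\big).$$
This is $O(2^{-i})$ if $N_i$ is large, since $\|\Delta f_<\|_2$ is bounded in terms of the earlier choices. By the Borel--Cantelli lemma, at almost every point of $Z_1\times\T^{n-2}$ we have, for all large $i$,
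$$\max_p|(E_{R_{i,p}}-E_{R_{i,0}})f|\ge\alpha_ic_i\log N_i-1.$$
Neither $\alpha_i$ nor $c_i$ depends on $N_i$, so we can make the right-hand side exceed $i\beta(2N_i^{17})$. Since $Z_1\times\T^{n-2}$ contains a flat ball, Theorem \ref{neg} follows.

\begin{proof}[Proof of Lemma \ref{block}]
Implied constants are independent of $N$. Fix $b<b_1<b_2<\tau<a$, and put
$$s=\sech\tau,\quad l=N^{17},\quad\Lambda=h^{-2}=l(l+1),\quad K=2N^5,\quad\eps=l^{-r-10}.$$
Choose an integer $m_0\equiv l\pmod2$ with $|m_0-s/h|\le1$. For $|j|\le2N$ let $m_j=m_0+Kj$, so that $hm_j=s+O(h^{1/2})$.

\emph{Step 1: spherical harmonics.} Let $Y_j=u_j(t)e^{im_j\theta}$ be the normalized spherical harmonic of degree $l$ and order $m_j$, with $u_j(0)>0$. The function $u_j$ is real and even, and it solves
$$h^2u''+(\rho_0-h^2m_j^2)u=0.$$
The classical formula for its value on the equator and Stirling's formula give
$$u_j(0)^2=\frac{2l+1}{4\pi}\,\frac{(l+m_j-1)!!\,(l-m_j-1)!!}{(l+m_j)!!\,(l-m_j)!!}=\frac{1+O(h)}{\pi^2\sqrt{1-h^2m_j^2}}.$$
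Define
\begin{equation}\label{phases}
q=\sqrt{\rho_0-s^2},\qquad\Theta'=\sqrt{\Lambda\rho_0-m_0^2},\qquad\sigma'=-s/q,
\end{equation}
with $\Theta(0)=\sigma(0)=0$. We apply the Liouville--Green approximation \cite{olver}, whose error is $O(h)$, and expand its phase to first order in $m_j-m_0$. Since $h(KN)^2\lesssim N^{-5}$, we obtain
\begin{equation}\label{wkb}
u_j=\frac1{\pi\sqrt q}\cos(\Theta+Kj\sigma)+O(N^{-5})
\end{equation}
on compact subsets of $(-\tau,\tau)$, together with the corresponding formula for $hu_j'$. As $\int_{-\tau}^\tau\rho_0/q=\pi$, it follows that
\begin{equation}\label{tight}
\lim_{\tau'\uparrow\tau}\ \limsup_{N\to\infty}\|Y_N\|_{L^2(|t|>\tau')}=0.
\end{equation}

Beyond the turning points we use an Agmon estimate. Let $u$ be a smooth function on the sphere containing only the angular frequencies $m_j$. Let $\zeta(t)$ be a real cutoff, constant near the poles and supported in $|t|\ge\tau'$ for some $\tau'>\tau$. Then
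$$\|\nabla(\zeta u)\|_2^2-\Lambda\|\zeta u\|_2^2=\|u\nabla\zeta\|_2^2-\mathrm{Re}\langle\zeta(\Delta_0+\Lambda)u,\zeta u\rangle.$$
On the support of $\zeta$ the ratio $\Lambda\rho_0/m_j^2$ is at most a constant less than $1$. Hence
\begin{equation}\label{agmon}
\|\nabla(\zeta u)\|_2+l\|\zeta u\|_2\lesssim\|u\nabla\zeta\|_2+\|\zeta(\Delta_0+\Lambda)u\|_2.
\end{equation}
Iterating with nested cutoffs shows that $Y_j=O(l^{-\infty})$ in $H^1(|t|>\tau')$ for each $\tau'>\tau$.

\emph{Step 2: splitting the eigenvalue.} Let $B$ be the Hermitian $N\times N$ matrix which has eigenvalue $k$ on the vector
$$\xi_k(j)=N^{-1/2}e^{-2\pi ijk/N},\qquad1\le j,k\le N.$$
Its entries are at most $N$ in modulus. Choose a real $\chi\in C_c^\infty(b_2,\tau)$ with $\int\chi\rho_0/q=2\pi$, and define the real function
$$V(t,\theta)=\chi(t)\sum_{\alpha,\alpha'=1}^NB_{\alpha\alpha'}\cos\big(2\Theta+K(\alpha+\alpha')\sigma\big)e^{iK(\alpha-\alpha')\theta}.$$
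Then $\|V\|_\infty\lesssim N^3$ and $\|V\|_{C^r}\lesssim N^3l^r$.

Only the terms with $\alpha-\alpha'=j'-j$ contribute to $\langle VY_j,Y_{j'}\rangle$. Insert \eqref{wkb} and expand the product of the three cosines. The integrals whose phase still contains $\Theta$ are $O(h)$, by integration by parts. Each pair $\alpha,\alpha'$ therefore contributes
$$B_{\alpha\alpha'}\Big(\frac1{2\pi}\int\frac{\chi\rho_0}q\cos\big(K(\alpha+\alpha'-j-j')\sigma\big)\,dt+O(N^{-5})\Big).$$
The integral is $O(1/K)$ unless $(\alpha,\alpha')=(j',j)$. Extending $B$ by zero, we get
$$\langle VY_j,Y_{j'}\rangle=B_{j'j}+O(N^{-3})\qquad(1\le j\le N,\ |j'|\le2N).$$
Let $\Pi$ be the projection onto the harmonics of degree $l$, and put $w_k=\sum_{j=1}^N\xi_k(j)Y_j$. The function $Vw_k$ contains only the frequencies $m_j$ with $|j|\le2N$, so
$$\|\Pi Vw_k-kw_k\|_2\lesssim N^{-2}.$$

Let $y_k$ solve $(\Delta_0+\Lambda)y_k=\Lambda(1-\Pi)Vw_k$ with $\Pi y_k=0$. The other eigenvalues of $-\Delta_0$ are at distance $\gtrsim l$ from $\Lambda$, so $\|y_k\|_2\lesssim l^2$ and $\|y_k\|_{H^2}\lesssim l^4$. With $\lambda_k=\Lambda(1+\eps k)$ we compute
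\begin{multline*}
\big((1+\eps V)\Delta_0+\lambda_k\big)(w_k+\eps y_k)\\=-\eps\Lambda(\Pi Vw_k-kw_k)+\eps^2(V\Delta_0y_k+\Lambda ky_k).
\end{multline*}
This is $O(\eps\Lambda N^{-2})$ in $L^2$.

For $|t|>\tau$ we have $(\Delta_0+\Lambda)y_k=-\Lambda\Pi Vw_k$, which is a combination of the $Y_j$ with polynomially bounded coefficients. So \eqref{agmon} shows that $y_k$ is also $O(l^{-\infty})$ in $H^1(|t|>\tau')$. Multiply $w_k+\eps y_k$ by a fixed cutoff in $C_c^\infty(-a,a)$ equal to $1$ near $[-\tau,\tau]$. The resulting functions $e_k$ are supported in $Z_a$ and satisfy
\begin{equation}\label{quasi}
\|(\Delta_\rho+\lambda_k)e_k\|_2\lesssim\eps\Lambda N^{-2}
\end{equation}
with $\rho=\rho_0/(1+\eps V)$.

\emph{Step 3: inserting the flat part.} We now replace $\rho_0$ by $\rho_*$ while keeping \eqref{quasi}. Let $I=r+10$, and put
$$\rho_h=\rho_*+\sum_{i=1}^Ih^{2i}W_i,$$
where the real functions $W_i\in C_c^\infty(b,b_1)$ are independent of $h$. For $z$ near $s$ the equation
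\begin{equation}\label{radial}
h^2u''+(\rho_h-z^2)u=0
\end{equation}
has no turning points on $[-b_1,b_2]$, so its propagator there is bounded in the variables $(u,hu')$. We claim that the $W_i$ can be chosen so that, whenever $|z-s|\lesssim h^{1/2}$, the propagator from $-b_1$ to $b_1$ differs by $O(h^{2I})$ from the one for $\rho_0$.

The formal solutions of \eqref{radial} are $g^{-1/2}\exp(\pm\frac ih\int g)$, where $g\sim\sum h^{2i}g_i(t,z)$ is determined by
$$g^2=\rho_h-z^2+h^2g^{1/2}(g^{-1/2})''.$$
Truncating at $i=I$ leaves an error $O(h^{2I+2})$ in \eqref{radial}, so it gives the propagator up to $O(h^{2I})$. We have $g_0=\sqrt{\rho_*-z^2}$. For $i\ge1$, $g_i$ equals $W_i/(2g_0)$ plus a local expression in $\rho_*,W_1,\dots,W_{i-1}$.

Let $g_i^0$ be the coefficients for $\rho_0$; they agree with the $g_i$ near $\pm b_1$. By equimeasurability, $\int_{-b_1}^{b_1}(g_0-g_0^0)\,dt=0$ for all $z$ near $s$. We choose the $W_i$ in turn so that
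$$\int_{-b_1}^{b_1}(g_i-g_i^0)\,dt=O(|z-s|^{4I}).$$
On expanding in $z^2-s^2$, this prescribes finitely many of the moments $\int W_i(\rho_0-s^2)^{-j-1/2}dt$. It can be arranged because these powers are linearly independent on $(b,b_1)$. The two total phases then differ by $O(h^{2I})$, which proves the claim.

Fix $k$. Put $\hbar=\lambda_k^{-1/2}$ and write $e_k=\sum_je_{kj}(t)e^{im_j\theta}$. On $[-b_1,b_2]$ we have $V=0$, so by \eqref{quasi}
$$\hbar^2e_{kj}''+(\rho_0-\hbar^2m_j^2)e_{kj}=G_j,\qquad\Big(\sum_j\|G_j\|_2^2\Big)^{1/2}\lesssim\eps N^{-2}.$$
Let $\tilde e_{kj}$ solve \eqref{radial} with $(h,z)$ replaced by $(\hbar,\hbar m_j)$, and with the same Cauchy data as $e_{kj}$ at $-b_1$. By the claim and Duhamel's formula, both $\tilde e_{kj}-e_{kj}$ and $h(\tilde e_{kj}-e_{kj})'$ are $O(h^{-1}\|G_j\|_2+h^{2I})$ on $[b_1,b_2]$.

Replace $e_{kj}$ by $\tilde e_{kj}$ on $[-b_1,b_1]$, and pass back to $e_{kj}$ on $[b_1,b_2]$ with a fixed cutoff. Since the commutator with the cutoff gains a factor $h$, the new function solves the equation for $\rho_\hbar$ on $[-b_1,b_2]$ up to $O(\|G_j\|_2+h^{2I})$ in $L^2$. Also $\rho_\hbar-\rho_h=O(h^2\eps N)$. The new functions, which we still call $e_k$, thus lie in $H^2$ and satisfy \eqref{quasi} with
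$$\rho=\rho_*+v,\qquad v=\sum_{i=1}^Ih^{2i}W_i+\rho_0\big((1+\eps V)^{-1}-1\big).$$
Here $\|v\|_{C^r}\lesssim h^2$. If $\eps_0$ is small enough, \eqref{quasi} persists for every $\rho$ allowed in the lemma.

From now on define $q,\Theta,\sigma$ by \eqref{phases} with $\rho_*$ in place of $\rho_0$, keeping the values of $\Theta$ and $\sigma$ at $t=-1$. By equimeasurability nothing changes for $|t|\ge1$. Combining \eqref{wkb} with the Liouville--Green approximation for $\tilde e_{kj}$, we have on compact subsets of $Z_\tau$
\begin{equation}\label{ek}
e_k=\frac1{\pi\sqrt q}\sum_{j=1}^N\xi_k(j)\cos(\Theta+Kj\sigma)e^{im_j\theta}+O(N^{-4}).
\end{equation}

\emph{Step 4: the partial sums.} Put
$$R_p^2=\Lambda\big(1+\eps(p+\tfrac12)\big),\qquad P_p=E_{R_p}-E_{R_0},\qquad F_p=N^{-1/2}\sum_{k\le p}e_k,$$
and let $F=F_N$. Extended by zero, the $e_k$ lie in the domain of $H$. Since $|\lambda_k-R_p^2|\ge\eps\Lambda/2$, the spectral theorem and \eqref{quasi} give $\|E_{R_p}e_k-1_{k\le p}e_k\|_2\lesssim N^{-2}$. Summing in $k$, and square summing in $p$, we get
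\begin{equation}\label{close}
\big\|\max_p|P_pF-F_p|\big\|_2\lesssim N^{-1}.
\end{equation}

Let $x_\pm=K(\theta\pm\sigma(t))$. By \eqref{ek},
\begin{equation}\label{Fp}
F_p=\frac{e^{im_0\theta}}{2\pi\sqrt q}\sum_\pm e^{\pm i\Theta}Q_p(x_\pm)+O(N^{-3})
\end{equation}
on compact subsets of $Z_\tau$, where
$$Q_p(x)=\frac1N\sum_{k=1}^p\sum_{j=1}^Ne^{ij(x-2\pi k/N)}=\frac{e^{iNx}-1}{2N}\sum_{k=1}^p\Big(1-i\cot\frac{x-2\pi k/N}2\Big).$$
Write $\|x\|$ for the distance from $x$ to $2\pi\Z$. The terms with $\|x-2\pi k/N\|\lesssim1/N$ contribute $O(1)$. Comparing the others with an integral gives
$$Q_p(x)=\frac{e^{iNx}-1}{2\pi i}\log\frac{\|x\|+1/N}{\|x-2\pi p/N\|+1/N}+O(1).$$

Since $|\sigma'|\sim1$ on $[-1,1]$, the four numbers $\|x_+\|$, $\|x_-\|$, $\|Nx_+\|$ and $\|x_+-x_-\|$ all exceed $\delta_1$ on $Z_1$, outside a set of measure $O(\delta_1)$. Fix $\delta_1$ so that the corresponding subset of $X$ has measure at most $\delta/2$. At any other point choose $p$ with $\|x_+-2\pi p/N\|\le\pi/N$. For large $N$ we then have $|Q_p(x_+)|\gtrsim\delta_1\log N$, while $|Q_p(x_-)|\lesssim\log(1/\delta_1)$. So at these points
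\begin{equation}\label{large}
\max_p|F_p|\ge c_1\log N,
\end{equation}
with $c_1>0$ independent of $N$.

\emph{Step 5: the function $f$.} It remains to replace $F$ by a uniformly bounded function which vanishes on $Z_b$. Since $Q_N(x)=e^{iNx}$, \eqref{Fp} gives
$$F=\frac1{\pi\sqrt q}\cos\Psi\,e^{im_N\theta}+O(N^{-3})$$
on compact subsets of $Z_\tau$, where $\Psi$ is a suitable primitive of $\sqrt{\Lambda\rho_*-m_N^2}$.

Fix $\gamma\in C_c^\infty(-\tau,\tau)$ such that $\zeta_2=\gamma'q/\rho_*$ equals $1$ on $[-b_2,b_2]$, and put
$$y=\frac h{2\pi}\,\gamma\,(h\Psi')^{-1/2}\sin\Psi\,e^{im_N\theta}.$$
Differentiating, and using $\rho-\rho_*=O(h^2)$, we find that $(\Delta_\rho+\Lambda)y=\zeta_2F+O(N^{-3})$. The eigenvalues in the range of $P_N$ are within $2\eps\Lambda N$ of $\Lambda$, so
$$\|P_N(\zeta_2F)\|_2\lesssim\eps\Lambda Nh+N^{-3}\lesssim N^{-3}.$$

On $|t|\ge b_2$ we have $F=Y_N+o(1)$ in $L^2$. Given $\delta_2>0$, \eqref{tight} therefore provides a cutoff $\zeta_1\in C_c^\infty(-\tau,\tau)$, equal to $1$ on $[-b_2,b_2]$, with $\|(1-\zeta_1)F\|_2\le\delta_2$ for all large $N$. The function
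$$f_0=(\zeta_1-\zeta_2)F$$
lies in $C_c^\infty(\{b<|t|<a\})$ and is bounded uniformly in $N$. For large $N$ it satisfies $\|P_N(F-f_0)\|_2\le2\delta_2$.

The Rademacher--Menshov inequality bounds the $L^2$ norm of the maximal partial sum of $N$ orthogonal functions by $C\log N$ times the norm of their sum, with $C$ absolute. Hence
$$\big\|\max_p|P_p(F-f_0)|\big\|_2\le2C\delta_2\log N.$$
Choose $\delta_2$ small in terms of $c_1$ and $\delta$. By \eqref{close}, \eqref{large} and Chebyshev's inequality, $\max_p|P_pf_0|\ge\frac12c_1\log N$ on $Z_1\times\T^{n-2}$, outside a set of measure at most $\delta$. The lemma follows with $f=f_0/\|f_0\|_\infty$.
\end{proof}

If no flat ball is wanted, one can take $\rho_*=\rho_0$ and all $W_i=0$. The width of $Z_1$ played no role. So there are metrics on $S^2$, arbitrarily close to the round one in $C^\infty$, for which the expansion of a continuous function diverges almost everywhere outside two arbitrarily small caps.

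\end{document}
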